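# A polynomial Northcott property for postcritically finite maps and preperiodic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the special points of arithmetic dynamics of algebraic degree at most $D$ are only polynomially many in $D$. The Mandelbrot set contains $O(D^2\log D)$ postcritically finite parameters of degree at most $D$, so almost all centers of period $n$ have degree at least $2^{n/2-o(n)}$. We prove a polynomial bound for postcritically finite rational maps of any fixed degree, excluding flexible Lattès maps. A polarized dynamical system of dimension $r$ has $O((D^2\log D)^r)$ preperiodic points of degree at most $D$, and $O((D\log D)^r)$ in any one field of degree $D$.

## 1. Introduction

A rational map is *postcritically finite* (PCF) if all its critical points have finite orbits. For $p_c(z)=z^2+c$, the PCF parameters are the centers of the hyperbolic components of the Mandelbrot set and the Misiurewicz points. The centers of exact period $n$ are the roots of the Gleason polynomial $G_n\in\mathbb Z[c]$. These roots are simple, and
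$$\deg G_n=\sum_{m\mid n}\mu(n/m)2^{m-1}\ge 2^{n-2}.$$

After describing these parameters combinatorially, Schleicher [Sc, §5] asks about their arithmetic: are the $G_n$ irreducible, and what are their Galois groups? This is a case of the general expectation that PCF maps and preperiodic points have large Galois orbits. We prove that this expectation holds on average.

### Results

Throughout, $D\ge1$ is an integer.

**Theorem A.** *There is an absolute constant $C$ such that at most $CD^2\log 2D$ PCF parameters $c$ satisfy $[\mathbb Q(c):\mathbb Q]\le D$. Consequently, with absolute implied constants:*

1. *for $0<\varepsilon\le1$, the proportion of centers of period $n$ having degree at most $\varepsilon\,2^{n/2}/\sqrt n$ is $O(\varepsilon^2)$;*
2. *$G_n$ has $O(\sqrt n\,2^{n/2})$ irreducible factors over $\mathbb Q$.*

The *algebraic degree* of a conjugacy class of maps is the size of its Galois orbit, that is, the degree of its field of moduli. We write $h$ for the absolute logarithmic Weil height, $h(f)$ for the height of the coefficient vector of $f$, and $\hat h_f$ for the canonical height. In dimension one, $\hat h_{\rm crit}(f)$ is the sum of $\hat h_f$ over the critical points, counted with multiplicity. It vanishes exactly when $f$ is PCF.

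**Theorem B.** *For every $d\ge2$ there are constants $C,c>0$ such that:*

1. *at most $C(D^2\log 2D)^{d-1}$ affine conjugacy classes of PCF polynomials of degree $d$ have algebraic degree at most $D$;*
2. *apart from flexible Lattès maps, at most $CD^{\kappa}$ conjugacy classes of rational maps $f$ of degree $d$ have algebraic degree at most $D$ and satisfy $\hat h_{\rm crit}(f)\le cD^{-2}$. Here $\kappa=2d\cdot4^d$. In particular, this bounds the number of PCF classes.*

**Theorem C.** *For $k\ge1$ and $d\ge2$ there are $C,c>0$, depending only on $k$ and $d$, with the following property. Let $K$ be a number field of degree $e$. Let $f:\mathbb P^k\to\mathbb P^k$ be a morphism given by forms of degree $d$ over $K$, and let $X\subset\mathbb P^k$ be any closed $K$-subvariety of pure dimension $r$. Put $\Lambda=eD^2(1+h(f))$. Then*
$$\#\Big\{x\in X(\overline K):\ [K(x):K]\le D,\ \ \hat h_f(x)\le \frac{c}{eD^2}\Big\}\le \deg X\cdot(C\Lambda\log2\Lambda)^r .$$

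The variety $X$ need not be smooth or invariant, and the bound does not depend on its height.

**Corollary D.** *Let $f$ be a polarized endomorphism of an $r$-dimensional projective variety over a number field $K$. With implied constants depending on $f$ and $K$:*

1. *$f$ has $O((D^2\log2D)^r)$ preperiodic points of degree at most $D$ over $K$;*
2. *$f$ has $O((D\log 2D)^r)$ preperiodic points over any one extension of degree $D$;*
3. *if $f$ is an endomorphism of $\mathbb P^r$ of degree $d$ and $0<\varepsilon\le 1$, the proportion of fixed points of $f^n$ having degree at most $\varepsilon d^{n/2}/\sqrt n$ is $O(\varepsilon^{2r})$.*

Up to logarithms, (2) is optimal in every dimension: the squaring map of $\mathbb P^r$ has at least $p^r$ preperiodic points over $\mathbb Q(\zeta_p)$. Up to the logarithm, (1) is optimal for $r=1$: there are at least $\sum_{m\le D}\varphi(m)\gg D^2$ roots of unity of degree at most $D$.

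### Previous results

*Centers.* The irreducible factors of $G_n$ modulo $2$ have degree $n$ or $n/2$; see Buff–Floyd–Koch–Parry [BFKP]. Hence every center has degree at least $n/2$, and $G_n$ has $O(2^n/n)$ factors. I know of no better published bounds for general $n$.

*Moduli spaces.* Ingram [In1] proved that PCF polynomials have bounded height. Benedetto–Ingram–Jones–Levy [BIJL] proved this for PCF rational maps other than flexible Lattès maps. Northcott's argument then gives $\exp(O(D^2))$ classes of algebraic degree at most $D$. Theorem B replaces this by a polynomial.

*Preperiodic points.* On $\mathbb P^1$, Corollary D(2) is a theorem of Baker [Ba]. For abelian varieties, polynomial bounds go back to Masser [Ma].

The closest general results are those of Yap [Ya, Theorems 1.5, 1.7, 1.8]. On a smooth variety, he shows that the preperiodic points of degree at most $D$ lie on a hypersurface of degree $O(D^{a})$, with $a$ depending on the map. On $\mathbb P^1$ this is a polynomial count, which he also derives from the equidistribution theorem of [FR]. I expect that argument would adapt to give some polynomial bound in Theorem A. On surfaces, he shows that most periodic points have exponentially large degree. On $\mathbb P^2$, he obtains a polynomial count of periodic points, assuming that there are only finitely many periodic curves.

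Theorem C counts all preperiodic points, in every dimension, unconditionally, with an exponent independent of the map.

*What is not proved.* We do not prove that $G_n$ is irreducible. The exponential lower bound in Theorem A holds for almost all centers, not for each center.

### Method

The principle that equidistribution constrains all small Galois orbits at once appears in [Ya]. To count points in higher dimension, one must apply it repeatedly on auxiliary subvarieties whose singularities and heights are not controlled.

We therefore replace equidistribution by a determinant estimate, Proposition 2.2, whose only geometric hypothesis compares the dimensions of two vector spaces. Its proof combines Fekete configurations with a decomposition theorem from spectral geometry [GNY]. In the projective case we apply it to the dynamical spanning sets of Baker [Ba] and Looper [Lo].

### Conventions

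We fix $K\subset\overline K\subset\mathbb C$ and put $e=[K:\mathbb Q]$. Varieties are reduced. "Irreducible" and "Galois-stable" refer to $K$. The degree of a variety is the sum of the degrees of its geometric components.

Heights use maximum norms. They therefore add under Segre products and do not increase when coordinates are deleted. For vector spaces $V,T$ of functions, $VT$ is the span of the products.

## 2. An auxiliary function

We use the following theorem of Grigor'yan, Netrusov and Yau [GNY, Theorem 1.1], which builds on work of Korevaar. We state it for the plane.

> There is an absolute constant $c_0\in(0,1]$ with the following property. For every finite non-atomic Borel measure $\nu$ on $\mathbb C$ and every $q\ge1$, there are $q$ annuli $\{r_j\le|z-a_j|<R_j\}$, with $0\le r_j<R_j<\infty$, each of measure at least $c_0\nu(\mathbb C)/q$, whose doubles
> $$\Omega_j=\{r_j/2\le|z-a_j|<2R_j\}$$
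> are pairwise disjoint.

Put $\gamma=c_0/2$.

**Lemma 2.1.** *Let $Z\subset\mathbb C$ consist of $H\ge q/\gamma$ distinct points. There are $q$ disjoint annuli $\Omega_j$ of the above form such that each set*
$$\Omega_j'=\{3r_j/4\le|z-a_j|\le4R_j/3\}$$
*contains at least $\gamma H/q$ points of $Z$.*

*Proof.* Let $100\rho$ be the least distance between two points of $Z$. Apply the theorem to the sum of the uniform probability measures on the discs of radius $\rho$ centered at the points of $Z$.

Each resulting annulus $\{r\le|z-a|<R\}$ meets at least $2\gamma H/q\ge2$ of these discs. In particular $R\ge49\rho$. The center $z$ of any such disc satisfies $r-\rho\le|z-a|\le4R/3$.

If $r\ge4\rho$, all these centers lie in $\Omega'$. If $r<4\rho$, at most one point of $Z$ satisfies $|z-a|<3r/4$. In both cases $\Omega'$ contains at least $2\gamma H/q-1\ge\gamma H/q$ points. ∎

**Proposition 2.2.** *Let $Y$ be an irreducible $K$-variety. Let $V\subset\mathcal O(Y)$ be a $K$-vector space with a basis $s=(s_1,\dots,s_H)$ having no common zero. Let $t\in\mathcal O(Y)$ be transcendental over $K$, and put $T_m=\operatorname{span}_K(1,t,\dots,t^m)$. Suppose that an integer $n$ and a real number $B\ge0$ satisfy*
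$$\dim(VT_{2n})\le\Big(1+\frac{\gamma}{4D}\Big)H, \tag{1}$$
$$n\ge20\gamma^{-1}eD\,(B+\log2H). \tag{2}$$
*Let $S\subset Y(\overline K)$ be a finite Galois-stable set whose points $y$ satisfy $[K(y):K]\le D$ and $h(s_1(y):\dots:s_H(y))\le B$. Then some nonzero element of $V$ vanishes on at least half of $S$.*

*Proof.* Put $\eta=\gamma/(4D)$. Since $t$ is transcendental, $tV\not\subset V$. So (1) gives $\eta H\ge1$, that is, $H\ge4D/\gamma$.

**Step 1: an almost extremal configuration.** Write $|s(x)|=\max_i|s_i(x)|$. For $\mathbf x\in Y(\mathbb C)^H$ put
$$W(\mathbf x)=\frac{|\det(s_i(x_j))|}{\prod_j|s(x_j)|}.$$
This function is continuous, and $W\le H^{H/2}$ by Hadamard's inequality. It is not identically zero, because $Y_{\mathbb C}$ is reduced and so the $s_i$ are linearly independent as functions on $Y(\mathbb C)$.

The geometric components of $Y$ are Galois conjugate and $t$ is transcendental, so $t$ is nonconstant on each of them. Thus the configurations with $t(x_1),\dots,t(x_H)$ distinct are dense. Fix one with $W(\mathbf x)>\frac12\sup W$.

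For $\mathbf y\in Y(\mathbb C)^H$ define
$$\operatorname{ev}_{\mathbf y}:V_{\mathbb C}\to\mathbb C^H,\qquad v\mapsto\big(v(y_j)/|s(y_j)|\big)_j,$$
and put $\mathcal E_{\mathbf y}=\operatorname{ev}_{\mathbf y}\circ\operatorname{ev}_{\mathbf x}^{-1}$. By Cramer's rule, each entry of $\mathcal E_{\mathbf y}$ has modulus $W(\mathbf x')/W(\mathbf x)\le2$, where $\mathbf x'$ is obtained by replacing one $x_i$ by one $y_j$. For Euclidean norms, therefore,
$$\|\mathcal E_{\mathbf y}\|\le2H,\qquad|\det\mathcal E_{\mathbf y}|=W(\mathbf y)/W(\mathbf x). \tag{3}$$

**Step 2: an annulus avoided by half of $S$.** Apply Lemma 2.1 to the points $t(x_i)$, with $q=2D$. The image under $t$ of a Galois orbit in $S$ has at most $D$ points, so it avoids at least half of the annuli $\Omega_j$.

By averaging, there are one annulus $\Omega$ and a Galois-stable set $S'\subset S$ such that
$$|S'|\ge|S|/2,\qquad t(S')\cap\Omega=\varnothing.$$
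Let $a,r,R$ be the parameters of $\Omega$. The set $I=\{i:t(x_i)\in\Omega'\}$ satisfies $|I|\ge2\eta H$.

**Step 3: configurations avoiding $\Omega$ have small determinant.** Consider
$$p(z)=\Big(\frac{z-a}{2R}\Big)^n+\Big(\frac{r}{2(z-a)}\Big)^n,$$
omitting the second term if $r=0$. On $\Omega'$ each term has modulus at most $(2/3)^n$. Outside $\Omega$, one term has modulus at least $1$ and the other at most $1/4$. Hence
$$|p|\le2(2/3)^n\ \text{ on }\Omega',\qquad|1/p|\le4/3\ \text{ on }\mathbb C\setminus\Omega. \tag{4}$$

Write $p=P/Q$ in lowest terms, so that $\deg P,\deg Q\le2n$. Consider the pairs $(u,v)\in V_{\mathbb C}^2$ satisfying
$$P(t)u=Q(t)v,\qquad v(x_i)=0\ \text{ for all }i\notin I.$$
The first equation takes place in $(VT_{2n})_{\mathbb C}$. By (1), these pairs form a space of dimension at least
$$2H-(1+\eta)H-(H-|I|)\ge\eta H.$$

The projection $(u,v)\mapsto u$ is injective on this space. Indeed, $Q$ has no zero on $\Omega'$, so $u=0$ forces $v(x_i)=0$ for all $i$, and hence $v=0$.

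Let $\mathbf y\in(S')^H$. For every such pair, (3) and (4) give
$$\|\operatorname{ev}_{\mathbf y}u\|\le\tfrac43\|\operatorname{ev}_{\mathbf y}v\|\le\tfrac43\cdot2H\,\|\operatorname{ev}_{\mathbf x}v\|\le2H\cdot\tfrac83\big(\tfrac23\big)^n\|\operatorname{ev}_{\mathbf x}u\|.$$
By (2) we have $n\ge14$, so $\frac83(\frac23)^n\le\exp(-n/3)$. Thus $\mathcal E_{\mathbf y}$ has norm at most $2H\exp(-n/3)$ on a subspace of dimension at least $\eta H$.

Extend an orthonormal basis of this subspace to one of $\mathbb C^H$. Hadamard's inequality and (3) yield
$$W(\mathbf y)\le H^{H/2}(2H)^H\exp(-n\eta H/3)\qquad\text{for all }\mathbf y\in(S')^H. \tag{5}$$

**Step 4: the product formula.** Suppose that no nonzero element of $V$ vanishes on $S'$. Since $S'$ is Galois-stable, the same holds for $V_{\overline K}$. So there is $\mathbf y\in(S')^H$ with $\xi=\det(s_i(y_j))\ne0$. Let $F/K$ be a finite extension over which all the $y_j$ are defined.

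At a finite place $w$ of $F$ we have $|\xi|_w\le\prod_j\max_i|s_i(y_j)|_w$. At an embedding $\sigma:F\to\mathbb C$ the same inequality holds with an extra factor $H^{H/2}$.

A fraction $1/e$ of these embeddings restrict to the identity on $K$. For them $\sigma\mathbf y\in(S')^H$, so the extra factor can be replaced by the right side of (5). The product formula now gives
$$0\le HB+\frac H2\log H+\frac1e\Big(H\log2H-\frac{n\eta H}{3}\Big).$$
Hence $n\le18\gamma^{-1}eD(B+\log2H)$, contradicting (2). ∎

## 3. Counting on projective varieties

The next statement involves no dynamics. The coefficients of the forms are arbitrary.

**Theorem 3.1.** *Let $F_0,\dots,F_N$ span the space of forms of degree $M$ on $\mathbb P^k$ over $K$. Let $B\ge0$, put $C_1=640k(k+1)\gamma^{-2}$, and suppose that*
$$M\ge C_1eD^2(B+\log2M). \tag{6}$$
*Then every closed $K$-subvariety $X\subset\mathbb P^k$ of pure dimension $r$ contains at most $(2M)^r\deg X$ points $x$ with $[K(x):K]\le D$ and $h(F_0(x):\dots:F_N(x))\le B$.*

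*Proof.* We first recall that the Hilbert function $H_X$ of the homogeneous coordinate ring satisfies
$$(m+1)H_X(m+1)\le(m+k+1)H_X(m). \tag{7}$$
To see this, fix a monomial order and consider the monomials outside the initial ideal of $X$. They form a basis of the coordinate ring and are closed under division. The left side of (7) is the sum of all exponents $a_i$ of all such monomials $x^a$ of degree $m+1$. If $a_i>0$, write $x^a=x_ix^b$, so that $a_i=b_i+1$. Each $x^b$ of degree $m$ accounts for at most $\sum_i(b_i+1)=m+k+1$. This proves (7).

We now use induction on $r$, the case $r=0$ being clear. We may assume that $X$ is irreducible. It suffices to bound any nonempty finite Galois-stable set $S$ of the points in question.

Choose a linear form $\ell$ over $K$ that vanishes nowhere on $S$. Put $Y=X\setminus\{\ell=0\}$, and let $V$ be the span of the functions $F_i/\ell^M$ on $Y$. Then $H=\dim V=H_X(M)\le(2M)^k$. Choose a basis of $V$ among these functions. It has no common zero, since $1\in V$, and its height on $S$ is at most $B$.

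Since $r\ge1$, some coordinate ratio $t=x_i/\ell$ is transcendental over $K$. Put $n=\lfloor\gamma M/(16kD)\rfloor$. By (7),
$$\dim(VT_{2n})\le H_X(M+2n)\le H\exp(2nk/M)\le\Big(1+\frac\gamma{4D}\Big)H.$$
By (6),
$$n\ge\frac{\gamma M}{32kD}\ge20\gamma^{-1}eD(k+1)(B+\log2M)\ge20\gamma^{-1}eD(B+\log2H).$$

Proposition 2.2 gives a form $G$ of degree $M$ over $K$ that vanishes on at least half of $S$ but not on $X$. The variety $X\cap\{G=0\}$ has pure dimension $r-1$ and degree at most $M\deg X$. By induction, $|S|/2\le(2M)^{r-1}M\deg X$. ∎

Dynamics supplies forms for which $B$ grows only like $\log M$. The spanning set in the next proof is essentially that of [Ba] and [Lo].

**Theorem 3.2.** *For $k\ge1$ and $d\ge2$ there are $C,c>0$ with the following property. For each $j\ge0$, let $\Phi_j:\mathbb P^k\to\mathbb P^k$ be given by forms $\Phi_{j,0},\dots,\Phi_{j,k}$ of degree $d^j$ over $K$ without common zero. Let $A\ge1$ and $\Lambda=eAD^2$. Then a closed $K$-subvariety $X$ of pure dimension $r$ contains at most $\deg X\,(C\Lambda\log2\Lambda)^r$ points $x$ such that $[K(x):K]\le D$ and*
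$$h(\Phi_j(x))\le A+\frac{c\,d^j}{eD^2}\qquad\text{for all }j\ge0.$$

*Proof.* The forms $\Phi_{j,0},\dots,\Phi_{j,k}$ are a regular sequence. Hence their ideal contains every form of degree greater than $(k+1)(d^j-1)$.

Given $m\ge1$, let $j$ be maximal with $(k+1)d^j\le m$, or let $j=0$ if $m\le k$. Every form of degree $m$ can then be written as $\sum_i\Phi_{j,i}Q_i$, where the $Q_i$ have degree
$$m-d^j\le\Big(1-\frac1{(k+1)d}\Big)m.$$

Iterating from $m=M$, we obtain $M=d^{j_1}+\dots+d^{j_L}$ with $L\le1+(k+1)d\log M$, such that the products $\Phi_{j_1,i_1}\cdots\Phi_{j_L,i_L}$ span the forms of degree $M$. At a point $x$ as in the statement, the vector of all these products has height
$$\sum_{l=1}^Lh(\Phi_{j_l}(x))\le B:=LA+\frac{cM}{eD^2}.$$

Take $c=1/(2C_1)$. Condition (6) becomes $M\ge2C_1eD^2(LA+\log2M)$. It holds for $M=\lceil C'\Lambda\log2\Lambda\rceil$ when $C'=C'(k,d)$ is large enough. Apply Theorem 3.1. ∎

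## 4. Proofs of Theorems A, B(1), C and Corollary D

**Proof of Theorem A.** Take $K=\mathbb Q$, $X=\mathbb P^1$ and $\Phi_j(c)=(1:p_c^{\,j+1}(0))$. This is a morphism of degree $2^j$.

If $c$ is PCF, it is a root of a monic integer polynomial $p_c^{\,m}(0)-p_c^{\,l}(0)$ with $m>l$. All its conjugates are PCF and so lie in the Mandelbrot set. Every $p_c^{\,j}(0)$ is therefore an algebraic integer whose conjugates have modulus at most $2$. Thus $h(\Phi_j(c))\le\log2$, and Theorem 3.2 with $A=1$ gives the bound $CD^2\log2D$. This bound extends to real $D\ge1$.

For (1), take $D=\varepsilon2^{n/2}/\sqrt n$; there is nothing to prove if $D<1$. The bound is $O(\varepsilon^22^n)$, and there are at least $2^{n-2}$ centers.

For (2), note that at most $2CD\log2D$ Galois orbits of PCF parameters have size in $(D/2,D]$. Summing dyadically, at most $4CD\log2D$ have size at most $D$. At most $2^n/D$ irreducible factors of $G_n$ have degree greater than $D$. Take $D=2^{n/2}/\sqrt n$. ∎

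**Proof of Theorem B(1).** We use a standard parametrization going back to Branner and Hubbard. For $u=(c_1,\dots,c_{d-2},a)\in\mathbb A^{d-1}$, put $c_0=0$ and
$$P_u(z)=a^d+d\int_0^z\prod_{i=0}^{d-2}(w-c_i)\,dw .$$
This polynomial is monic in $z$ and homogeneous of degree $d$ in $(z,u)$. Its critical points are the $c_i$.

Every affine conjugacy class is represented by at least one and at most $b=(d-1)\,d!$ values of $u$. So a class of algebraic degree at most $D$ is represented by a point $u$ of degree at most $bD$.

The critical values $P_u(c_i)$ are forms of degree $d$ in $u$ whose only common zero is $u=0$. Indeed, if all critical values vanish, then $P_u$ has a single root. Since $0$ is critical, $P_u=z^d$.

Put $\Phi_0(u)=(1:u)$, and for $j\ge1$ put
$$\Phi_j(u)=\big(1:P_u^j(c_0):\dots:P_u^j(c_{d-2})\big).$$
By induction, $P_u^j(c_i)$ has degree $d^j$ in $u$, with top homogeneous part $P_u(c_i)^{d^{j-1}}$. So $\Phi_j$ extends to an endomorphism of $\mathbb P^{d-1}$ given by forms of degree $d^j$.

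It remains to bound $h(\Phi_j(u))$ when $P_u$ is PCF; compare [In1]. For each place $v$ of $\mathbb Q$ there is $C_v\ge1$, equal to $1$ for almost all $v$, with two properties:

* $\max_i|P_u(c_i)|_v\ge C_v^{-1}\|u\|_v^d$ for all $u\in\overline{\mathbb Q}_v^{\,d-1}$, by the Nullstellensatz;
* every $z$ with $|z|_v>C_v\max(1,\|u\|_v)$ escapes to infinity under $P_u$.

If $P_u$ is PCF, these imply $\|u\|_v\le C_v^2$ and $|P_u^j(c_i)|_v\le C_v^3$. Hence $h(\Phi_j(u))\le3\sum_v\log C_v$ for all $j$. Apply Theorem 3.2 with $bD$ in place of $D$. ∎

**Proof of Theorem C.** We have the standard estimate [CS]
$$|\hat h_f(x)-h(x)|\le C_2(1+h(f)),\qquad C_2=C_2(k,d)\ge1. \tag{8}$$
It follows by telescoping from $|h(f(x))-d\,h(x)|\ll_{k,d}1+h(f)$. The nontrivial half of this last inequality comes from the universal identities $\operatorname{Res}(f)\,x_i^{\rho}=\sum_lQ_{il}f_l$, in which the $Q_{il}$ are integer polynomials in $x$ and the coefficients of $f$.

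By (8), $h(f^j(x))\le d^j\hat h_f(x)+C_2(1+h(f))$. Apply Theorem 3.2 with $\Phi_j=f^j$ and $A=C_2(1+h(f))$. ∎

**Proof of Corollary D.** By Fakhruddin [Fa, Corollary 2.2], a polarized endomorphism over $K$ extends to an endomorphism of $\mathbb P^k$ for a suitable projective embedding over $K$. Theorem C then gives (1). For (2), apply Theorem C over the given extension field, to points of relative degree $1$.

By Briend–Duval [BD], $f^n$ has $(1+o(1))d^{rn}$ distinct fixed points on $\mathbb P^r$. So (3) follows from (1). ∎

## 5. The moduli space of rational maps

On the moduli space of rational maps, iterating the critical points does not give endomorphisms of a projective space, so Theorem 3.2 does not apply. The following substitute needs only one map that strongly expands heights.

**Theorem 5.1.** *For each $k\ge1$ there is $C_3=C_3(k)$ with the following property. Let $U\subset\mathbb A^k$ be an irreducible locally closed $K$-subvariety, with closure $\overline U\subset\mathbb P^k$. Let $\Psi=(\Psi_0:\dots:\Psi_N)$ be given by polynomials over $K$ of degree at most $\Delta$, where $\Delta\ge1$, without common zero on $U$. Let $A\ge1$, and suppose that for some integer $m\ge C_3eAD^2$,*
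$$h(\Psi(x))-m\,h(x)\ \text{ is bounded below on }U(\overline K). \tag{9}$$
*Then at most $(4\Delta^{k+1}\deg\overline U)^{2^{\dim U}}$ points $x\in U(\overline K)$ satisfy*
$$[K(x):K]\le D,\qquad h(x)\le A,\qquad h(\Psi(x))\le A.$$

The lower bound in (9) may be arbitrary.

*Proof.* Put $\Theta=4\Delta^{k+1}$. Let $X\subset\overline U$ be closed and irreducible of dimension $r$. Let $S\subset X\cap U$ be a nonempty finite Galois-stable set of points as in the statement. We prove by induction on $r$ that
$$|S|\le\Theta^{2^r-1}(\deg X)^{2^r}. \tag{10}$$
This is clear for $r=0$, so assume $r\ge1$.

Choose a $K$-linear combination $\lambda$ of the $\Psi_i$ that vanishes nowhere on $S$. On $Y=(X\cap U)\setminus\{\lambda=0\}$, consider the spaces of functions
$$\mathcal A=\operatorname{span}_K(1,x_1,\dots,x_k),\qquad\mathcal L=\operatorname{span}_K(\Psi_0/\lambda,\dots,\Psi_N/\lambda).$$
Both contain $1$.

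**Step 1: intersection numbers.** Let $\Gamma\subset\mathbb P^k\times\mathbb P^N$ be the closure of the graph of $\Psi|_Y$. Let $\alpha$ and $\beta$ be the hyperplane classes of the two factors, and put $a_i=\alpha^{r-i}\beta^i\cdot\Gamma$. Then $a_0=\deg X$. We claim that
$$m\,a_{i-1}\le a_i\le\Delta\,a_{i-1}\qquad(1\le i\le r). \tag{11}$$

Homogenize the $\Psi_l$ to degree $\Delta$, and let $y_l$ be the coordinates of $\mathbb P^N$. The quotients $\Psi_l(x)/y_l$ glue to a nonzero section of $\Delta\alpha-\beta$ on $\Gamma$. Since $\alpha$ and $\beta$ are nef, this gives the upper bound.

For the lower bound, cut $\Gamma_{\overline K}$ by $r-i$ general hyperplanes from the first factor and $i-1$ from the second. The result is an effective $1$-cycle. The complement of the graph in $\Gamma$ has dimension at most $r-1$, so every component $Z$ of this cycle meets the graph.

If $(m\alpha-\beta)\cdot Z>0$, then $m\alpha-\beta$ is ample on $Z$. Its height is then unbounded above on every nonempty open subset of $Z$, contradicting (9). So $\beta\cdot Z\ge m\,\alpha\cdot Z$. Summing over the components proves (11).

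Put $E=a_r$. By (11), $1\le E\le\Delta^r\deg X$. Define
$$V=(\mathcal A\mathcal L)^E,\qquad H=\dim V.$$

**Step 2: a lower bound for $H$.** Since $a_r>0$, the image of $\Gamma$ in $\mathbb P^N$ has dimension $r$. A general linear projection over $K$ gives a morphism $\Gamma\to\mathbb P^r$ of degree $a_r=E$, defined by elements $\phi_0,\dots,\phi_r$ of $\mathcal L$. Thus $K(Y)$ has degree $E$ over the rational function field $F=K(\phi_1/\phi_0,\dots,\phi_r/\phi_0)$.

The $F$-spans of $\mathcal A^0\subset\mathcal A^1\subset\cdots$ increase strictly until they equal $K(Y)$. Indeed, once two consecutive spans agree, that span is a finite-dimensional $F$-algebra inside $K(Y)$. It is therefore a field, and it contains all the $x_i$.

So $\mathcal A^E$ contains an $F$-basis of $K(Y)$. The products of these $E$ basis elements with the monomials of degree $E$ in $\phi_0,\dots,\phi_r$ lie in $V$ and are linearly independent over $K$. Hence
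$$H\ge a_r\binom{E+r}{r}. \tag{12}$$

**Step 3: a matching upper bound.** In characteristic zero, a reduced projective variety $Z$ of pure dimension $r$ satisfies
$$h^0(Z,\mathcal O(j))\le\deg Z\binom{j+r}{r}\qquad(j\ge0).$$
This standard bound is clear for $r=0$. For $r\ge1$, a general hyperplane section $Z'$ is reduced and $h^0(Z,\mathcal O(-1))=0$. So $h^0(Z,\mathcal O(j))\le\sum_{i=0}^jh^0(Z',\mathcal O(i))$, and the bound follows by induction.

For an integer $b\ge1$, the class $b\alpha+\beta$ is very ample on $\Gamma$, and $(\mathcal A^b\mathcal L)^E$ embeds in the space of sections of $E(b\alpha+\beta)$. By (11),
$$(b\alpha+\beta)^r\cdot\Gamma=\sum_i\binom ri b^{r-i}a_i\le(1+b/m)^ra_r .$$
Therefore
$$\dim(\mathcal A^b\mathcal L)^E\le\Big(1+\frac bm\Big)^ra_r\binom{E+r}{r}. \tag{13}$$
Taking $b=1$ gives $H\le2^rE(E+1)^r$, and hence $\log2H\le(2k+2)E$.

**Step 4: the induction.** The space $V$ is spanned by products of a monomial of degree $E$ in $1,x_1,\dots,x_k$ with a monomial of degree $E$ in the $\Psi_l/\lambda$. Choose a basis among these products. It has no common zero, since $1\in V$, and its height on $S$ is at most $B=2AE$.

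Choose a transcendental $t\in\mathcal A$, and put
$$b_0=\lceil20\gamma^{-1}eD(2A+2k+2)\rceil,\qquad n=b_0E.$$
Then (2) holds. Moreover $VT_{2n}\subset(\mathcal A^{2b_0+1}\mathcal L)^E$. By (12) and (13),
$$\dim(VT_{2n})\le\Big(1+\frac{2b_0+1}{m}\Big)^kH.$$
So (1) holds if $m\ge8\gamma^{-1}kD(2b_0+1)$, which is true for a suitable $C_3(k)$.

Proposition 2.2 gives a nonzero function $G/\lambda^E\in V$ that vanishes on at least half of $S$. Here $G$ is a polynomial over $K$ of degree at most $E(1+\Delta)\le\frac12\Theta\deg X$. The hypersurface defined by $G$ meets $X$ in components of dimension $r-1$ and total degree at most $\frac12\Theta(\deg X)^2$. Applying the induction hypothesis to these components gives
$$|S|\le2\,\Theta^{2^{r-1}-1}\Big(\tfrac12\Theta(\deg X)^2\Big)^{2^{r-1}}\le\Theta^{2^r-1}(\deg X)^{2^r}.$$
This proves (10), and the theorem follows by taking $X=\overline U$. ∎

**Proof of Theorem B(2).** We use three known facts.

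* The moduli space $\mathrm M_d$ is an affine variety over $\mathbb Q$ of dimension $2d-2$ [Si]. Fix an affine embedding, with height $h_{\mathrm M}\ge0$.
* The Lattès classes of degree $d$ consist of finitely many algebraic curves of flexible Lattès maps and finitely many further points [Mi]. So their Zariski closure $\mathcal Z$, which is defined over $\mathbb Q$, contains only finitely many classes that are not flexible Lattès.
* Ingram's theorem [In2, Theorem 1] gives $h_{\mathrm M}([f])\ll_d\hat h_{\rm crit}(f)+1$ for all non-Lattès $f$ over $\overline{\mathbb Q}$.

It suffices to count classes in $\mathrm M_d\setminus\mathcal Z$.

Let $\mathcal R\subset\mathbb P^{2d+1}\times(\mathbb P^1)^{2d-2}$ be the variety of tuples $(f,c_1,\dots,c_{2d-2})$, where $f$ has degree $d$ and critical divisor $\sum[c_i]$. The natural morphism $\pi:\mathcal R\to\mathrm M_d$ is surjective.

Given an irreducible subvariety of $\mathrm M_d\setminus\mathcal Z$, choose a closed point in the fiber over its generic point and spread it out. This gives a dense affine open subset $T$ and an irreducible locally closed $U\subset\mathcal R$ such that $\pi:U\to T$ is finite and surjective. We can arrange that $U$ lies in a product of standard affine charts, so that $U\subset\mathbb A^k$ with $k=4d-1$.

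By Noetherian induction, finitely many such sets $T$ cover $\mathrm M_d\setminus\mathcal Z$. They are chosen once and for all, independently of $D$. Fix one of them. The constants $b,C_4,C_5,A$ below depend only on $d$.

The fibers of $U\to T$ have at most $b$ points. So a class in $T$ of algebraic degree at most $D$ lifts to a point $u=(f_u,c_1,\dots,c_{2d-2})$ of degree at most $bD$.

The coordinates of $U$ are integral over $\mathcal O(T)$, so $h(u)\ll h_{\mathrm M}(\pi(u))+1$. By Ingram's theorem,
$$h(u)\le C_4\big(\hat h_{\rm crit}(f_u)+1\big)\qquad\text{on }U(\overline{\mathbb Q}). \tag{14}$$

Let $\Psi^{(j)}(u)$ be the Segre product of the points $f_u^j(c_1),\dots,f_u^j(c_{2d-2})$. Each $f_u^j(c_i)$ is given by two polynomials in $u$ of degree at most $2d^j$ without common zero on $U$. So $\Psi^{(j)}$ is given by polynomials of degree at most $\Delta=4d^{j+1}$ without common zero on $U$. By (8),
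$$\big|h(\Psi^{(j)}(u))-d^j\,\hat h_{\rm crit}(f_u)\big|\le C_5\big(h(u)+1\big)\qquad\text{for all }j\ge0. \tag{15}$$

These estimates have two consequences. First,
$$h(\Psi^{(j)}(u))\ge(d^j/C_4-C_5)\,h(u)-d^j-C_5\qquad\text{on }U(\overline{\mathbb Q}).$$
Second, there is $A\ge1$, independent of $j$, such that $\hat h_{\rm crit}(f_u)\le d^{-j}$ implies $h(u)\le A$ and $h(\Psi^{(j)}(u))\le A$.

Put $m=\lceil C_3A(bD)^2\rceil$, and let $j$ be minimal with $d^j/C_4-C_5\ge m$. Then $\Psi^{(j)}$ satisfies (9), and $d^j\ll_dD^2$. Hence $\Delta\ll_dD^2$, and $cD^{-2}\le d^{-j}$ for a sufficiently small $c=c(d)$.

Apply Theorem 5.1 with $K=\mathbb Q$ and with $bD$ in place of $D$. Since $k+1=4d$ and $\dim U\le2d-2$, the number of classes to be counted in $T$ is at most
$$\big(4\Delta^{4d}\deg\overline U\big)^{2^{2d-2}}\ll_dD^{\,8d\cdot4^{d-1}}=D^{\kappa}.$$
Summing over the finitely many sets $T$ completes the proof. ∎

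## References

[Ba] M. Baker, *A lower bound for average values of dynamical Green's functions*, Math. Res. Lett. 13 (2006).

[BD] J.-Y. Briend, J. Duval, *Exposants de Liapounoff et distribution des points périodiques d'un endomorphisme de $\mathbb{CP}^k$*, Acta Math. 182 (1999).

[BFKP] X. Buff, W. Floyd, S. Koch, W. Parry, *Factoring Gleason polynomials modulo 2*, J. Théor. Nombres Bordeaux 34 (2022).

[BIJL] R. Benedetto, P. Ingram, R. Jones, A. Levy, *Attracting cycles in $p$-adic dynamics and height bounds for postcritically finite maps*, Duke Math. J. 163 (2014).

[CS] G. Call, J. Silverman, *Canonical heights on varieties with morphisms*, Compositio Math. 89 (1993).

[Fa] N. Fakhruddin, *Questions on self maps of algebraic varieties*, J. Ramanujan Math. Soc. 18 (2003).

[FR] C. Favre, J. Rivera-Letelier, *Équidistribution quantitative des points de petite hauteur sur la droite projective*, Math. Ann. 335 (2006).

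[GNY] A. Grigor'yan, Y. Netrusov, S.-T. Yau, *Eigenvalues of elliptic operators and geometric applications*, Surveys in Differential Geometry IX (2004).

[In1] P. Ingram, *A finiteness result for post-critically finite polynomials*, Int. Math. Res. Not. (2012); arXiv:1010.3393.

[In2] P. Ingram, *The critical height is a moduli height*, Duke Math. J. 167 (2018); arXiv:1610.07904.

[Lo] N. Looper, *Arakelov–Green's functions for dynamical systems on projective varieties*, arXiv:2404.06981.

[Ma] D. Masser, *Small values of the quadratic part of the Néron–Tate height on an abelian variety*, Compositio Math. 53 (1984).

[Mi] J. Milnor, *On Lattès maps*, in *Dynamics on the Riemann Sphere*, Eur. Math. Soc., 2006.

[Sc] D. Schleicher, *Rational parameter rays of the Mandelbrot set*, Stony Brook IMS Preprint 1997/13; Astérisque 261 (2000).

[Si] J. Silverman, *The space of rational maps on $\mathbb P^1$*, Duke Math. J. 94 (1998).

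[Ya] J. W. Yap, *Quantitative equidistribution of small points for canonical heights*, arXiv:2410.21679.
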